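\documentclass{article}
\usepackage{amsmath,amssymb}
\advance\textwidth 1.3in \advance\oddsidemargin -0.65in
\advance\textheight 1in \advance\topmargin -0.5in

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Cor}[thm]{Corollary}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\Fol}{\mbox{\rm F\o l}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ob}{{\rm ob}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bR}{{\bf R}}
\newcommand{\QED}{\hfill\rule{1.5mm}{3mm}\medskip}

\title{Quasidiagonalizing Projections from F\o lner Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an effective form of Rosenberg's conjecture. Let $G$ be an infinite finitely generated amenable group, let $0<\ep<1$, and let $N$ be the value of its F\o lner function at $10^{12}\ep^{-4}$. We show that, for every finite $F\subset G$, the projection onto $\ell^2(F)$ can be altered on at most
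$$
\exp\exp\exp(N^C)\,|\partial F|
$$
points to a projection which commutes with the generators to within $\ep$ in operator norm. Here $C$ is an absolute constant. The dependence on $F$ is optimal. It follows that the dimension of operator norm matrix approximations of $G$ is bounded explicitly by two values of the F\o lner function.
\end{abstract}

\section{Introduction}

The finite dimensional approximation theory of amenable groups has changed a great deal since 2015. Rosenberg (\cite{Ha}) showed that a discrete group with quasidiagonal reduced $C^*$-algebra is amenable, and the converse became known as Rosenberg's conjecture. Ozawa, R\o rdam and Sato (\cite{ORS}) proved it for elementary amenable groups, and Tikuisis, White and Winter (\cite{TWW}) proved it in general. Thus every amenable group is MF, that is, approximable by unitary matrices in operator norm. Schafhauser found a second proof (\cite{Sc1}) and then embedded these algebras in the universal UHF algebra (\cite{Sc2}). For related work see \cite{CDE}, \cite{Mo} and the surveys \cite{Sc3} and \cite{Th}.

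The general proofs take place in ultrapowers. They depend on the Universal Coefficient Theorem (UCT), which is supplied by \cite{HK} and \cite{Tu}. They leave open the problem of constructing the approximations from F\o lner sets and of estimating their size. For approximation in the Hamming or Hilbert--Schmidt metric this is easy, and the dimension is bounded by the F\o lner function (see \cite{AC}). In operator norm, constructions are known when finite quotients are at hand. Examples are Berg's technique for $\Z$ (\cite{Be}), the construction of Orfanos for residually finite groups (\cite{Or}), and those of Carri\'on, Dadarlat and Eckhardt for LEF groups and for central quotients of residually finite groups (\cite{CDE}). The last paper also makes Rosenberg's implication quantitative. For the converse, as far as we know, no explicit bound valid for all amenable groups has been available.

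Let $G$ be an infinite group generated by a finite symmetric set $S$ containing the identity $e$, and let $\lambda$ be the left regular representation. Put $\partial F=SF\setminus F$. Recall that the F\o lner function is
$$
\Fol(t)=\min\{|F|: \emptyset\ne F\subset G \mbox{ finite},\ |\partial F|\le |F|/t\}.
$$
We write $\chi_F$ for the characteristic function of $F$ and for the projection onto $\ell^2(F)$. An operator $a$ is {\it supported on} $Y$ if $a=\chi_Ya\chi_Y$. The commutators $[\lambda_s,\chi_F]$ have rank at most $2|\partial F|$, but those which are nonzero have norm one, however good a F\o lner set $F$ is.

In this paper we show that this defect can be repaired at a cost proportional to the boundary. Let $0<\ep<1$, and suppose that $N=\Fol(10^{12}\ep^{-4})$ is finite. Put $M=\exp\exp\exp(N^C)$, where $C$ is an absolute constant. Theorem \ref{Main} gives, for every finite $F\subset G$, a projection $P$ on $\ell^2(G)$ and a set $Y\subset G$ such that

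(1) $\|\lambda_sP-P\lambda_s\|<\ep$ for all $s\in S$,

(2) $P-\chi_F$ is supported on $Y$, and

(3) $|Y|\le M|\partial F|$.

\noindent
Conditions (1) and (2) force $|Y|\ge|\partial F|/|S|$, so only the constant in (3) can be improved. We do not claim that our $M$ is close to the best one. For amenable $G$ we obtain operator norm approximations of dimension at most $2\,\Fol(M/\ep)$ (Corollary \ref{Cor}). The proof does not use the UCT, $KK$-theory or the theorem of \cite{TWW}.

The proof has three parts. First, the translates $\chi_{gF}$ are joined into an equivariant family of projections over a simplicial complex, with control of both Lipschitz constants and supports. Lipschitz control in the $K$-theory of complexes was developed by Wang, Xie and Yu (\cite{WXY}). We also have to control matrix sizes, and for this we go back to the periodicity proof of Atiyah and Bott (\cite{AB}). Second, the family is turned into a single almost invariant projection by a Bott--Dirac operator. This is a quantitative form of Kasparov's dual Dirac method (\cite{Ka}). The operator, and the use of weights to make its resolvent compact, come from Higson, Kasparov and Trout (\cite{HKT}, \cite{HK}). Third, the auxiliary dimensions are absorbed into $F$ and its complement. Correcting a $K$-theory class by solving a linear system, and absorbing a tracially small summand in a large one, are techniques from classification theory (\cite{Ln}, \cite{DE}). Absorption of this kind is also central to \cite{TWW} and \cite{Sc1}.

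Section 2 contains the estimates for the Bott--Dirac operator. Section 3 contains a controlled form of Bott periodicity and a lemma on integer matrices. The equivariant family is constructed in Section 4, and the main theorem is proved in Section 5.

\section{A Fock Space Construction}

\begin{NN}\label{Not}
{\rm
Throughout, $G$ and $S$ are as above. The letter $C$ denotes an absolute constant which may increase from one occurrence to the next. We write $\exp_2=\exp\circ\exp$ and $\exp_3=\exp\circ\exp_2$. Let $|g|$ be the word length and put $d(g,h)=|gh^{-1}|$, so that $d(sg,g)\le1$ for $s\in S$. For a function $f$ on $G$ put $(sf)(g)=f(s^{-1}g)$.

Fix $0<\eta\le10^{-3}$ and suppose that $N=\Fol(\eta^{-4})$ is finite. Choose $F_0$ with $|F_0|=N$ and $|\partial F_0|\le\eta^4N$. Since $G$ is infinite, $\partial F_0\neq\emptyset$. Hence
$$
N\ge\eta^{-4}\ge 10^{12}\quad\mbox{and}\quad |S|\le|SF_0|\le2N.
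$$
By minimality, $F_0$ is not the union of two nonempty sets $F'$, $F''$ with $SF'\cap SF''=\emptyset$. After a right translation we may therefore assume that $e\in F_0\subset S^{2N}$. The unit vector $\xi=N^{-1/2}\chi_{F_0}$ satisfies
\begin{equation}\label{xi}
\|s\xi-\xi\|_2\le2\eta^2\qquad(s\in S).
\end{equation}
Set
$$
\omega(g)=(1+\eta)^{d(g,SF_0)},\qquad \Sigma=\{g:\omega(g)^2\le N\},\qquad B=S^{3N}.
$$
Then $\omega=1$ on $SF_0$, $|s\omega-\omega|\le\eta\omega$ for $s\in S$, and $SF_0\subset\Sigma\subset B$.
}
\end{NN}

\begin{NN}\label{Fock}
{\rm
Let $\cal F$ be the tensor product of the symmetric and the antisymmetric Fock space of $\ell^2(G)$. It has an orthonormal basis $e_{\nu,A}$, where $\nu:G\to\{0,1,2,\dots\}$ has finite support and $A\subset G$ is finite. Let $a_g$ and $\psi_g$ be the annihilation operators of the two factors. Thus $a_ge_{\nu,A}=\nu(g)^{1/2}e_{\nu-\delta_g,A}$, the $\psi_g$ satisfy the canonical anticommutation relations, and the two families commute. The natural representation $U$ of $G$ on $\cal F$ satisfies $U_sa_gU_s^*=a_{sg}$ and $U_s\psi_gU_s^*=\psi_{sg}$.

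Define $\gamma e_{\nu,A}=(-1)^{|A|}e_{\nu,A}$ and $o=(1-\gamma)/2$. Let $\Omega$ be the projection onto the vacuum vector $e_{0,\emptyset}$. These three operators commute with $U$.

For real functions $w$ and $z$ on $G$, with $z$ finitely supported, define
$$
D(w,z)=\sum_g w(g)\big[(a_g-z(g))\psi_g^*+(a_g-z(g))^*\psi_g\big]
$$
on the linear span ${\cal F}_0$ of the basis. The summands anticommute with one another and with $\gamma$. Squaring them gives
\begin{equation}\label{sq}
\|D(w,z)\phi\|^2=\sum_gw(g)^2\big(\|(a_g-z(g))\phi\|^2+\|\psi_g\phi\|^2\big).
\end{equation}
The anticommutation relations also give
\begin{equation}\label{shift}
\|D(w,z)-D(w,z')\|=\|w(z-z')\|_2 .
\end{equation}
The operator $D(w,0)$ preserves the finite dimensional subspaces on which $\nu+\chi_A$ is fixed. So each $D(w,z)$ is essentially self-adjoint, and we use the same symbol for its closure. Note that
$$
D(\omega,0)^2e_{\nu,A}=\sum_g\omega(g)^2(\nu(g)+\chi_A(g))\,e_{\nu,A}.
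$$

Let $n\ge N^2$ be an integer, to be chosen in Section 5. Put
$$
D_t=\frac1{\eta\sqrt n}D\big(\omega,(1-t)\sqrt n\,\xi\big)\quad(0\le t\le1),\qquad D_t=e^{t-1}D_1\quad(t\ge1).
$$
Let $R_t=(\gamma+D_t)^{-1}$ and $R_\infty=\Omega$. Since $(\gamma+D_t)^2=1+D_t^2$, we have $\|R_t\|\le1$ and $\|D_tR_t\|\le1$. Finally, let $V$ be the operator which multiplies $e_{\nu,A}$ by
$$
V(\nu)=\big\|\omega\,(\sqrt{\nu/n}-\xi)\big\|_2.
$$
}
\end{NN}

The next lemma says that $R_t$ is an almost invariant path of compact operators. It starts at an operator concentrated where $\nu/n$ is close to $\xi^2$ and ends at $\Omega$. It is essential that the bounds in (2) and (3) do not depend on $n$.

\begin{Lem}\label{LR}
For $s\in S$ and $t,t'\ge0$ the following hold.

(1) $oR_t+R_to=R_t-R_t^2$.

(2) $\|U_sR_tU_s^*-R_t\|\le4\eta$ and $\|R_t-R_{t'}\|\le|t-t'|/\eta$.

(3) $\|VR_0\|\le\eta$.

(4) $\|R_t-\Omega\|\le\eta$ if $t\ge\log n$.

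(5) Let $\Pi$ be the spectral projection of $D(\omega,0)^2$ for $[0,n^2]$. Then $\|(1-\Pi)R_t\|\le\eta$ and ${\rm rank}\,\Pi\le\exp(n^N)$.
\end{Lem}

{\it Proof:} (1) We have $R_t=(\gamma+D_t)(1+D_t^2)^{-1}$. Hence $\gamma R_t+R_t\gamma=2R_t^2$, which is the assertion.

(2) For $z=c\sqrt n\,\xi$ with $0\le c\le1$,
$$
U_sD(\omega,z)U_s^*-D(\omega,z)=D(s\omega-\omega,z)+\big(D(s\omega,sz)-D(s\omega,z)\big).
$$
Apply (\ref{sq}) to the first term, and (\ref{shift}) and (\ref{xi}) to the second. This gives
$$
\|(U_sD_tU_s^*-D_t)\phi\|\le\eta\|D_t\phi\|+3\eta\|\phi\|.
$$
So the two operators have the same domain, and the resolvent identity gives the first estimate. The second follows from (\ref{shift}) on $[0,1]$, and from $\frac{d}{dt}R_t=-R_tD_tR_t$ on $[1,\infty)$.

(3) Fix $g$ and $\phi\in{\cal F}_0$, and let $\phi_k$ be the component of $\phi$ with $\nu(g)=k$. Then
$$
2|\langle a_g\phi,\phi\rangle|\le\sum_k\sqrt{k+1}\,(\|\phi_k\|^2+\|\phi_{k+1}\|^2)\le\sum_k(2\sqrt k+1)\|\phi_k\|^2 .
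$$
Hence $\|(a_g-z)\phi\|^2\ge\sum_k(\sqrt k-z)^2\|\phi_k\|^2-z\|\phi\|^2$ for $z\ge0$. Since $\sum_g\xi(g)=\sqrt N$ and $\omega=1$ on $F_0$, (\ref{sq}) yields
$$
\eta^2\|D_0\phi\|^2\ge\|V\phi\|^2-\sqrt{N/n}\,\|\phi\|^2\ge\|V\phi\|^2-\eta^2\|\phi\|^2 .
$$
Thus $\|V\phi\|\le\eta\|(\gamma+D_0)\phi\|$ on a core, and (3) follows.

(4) We have $R_t\Omega=\Omega$ and $D_t^2\ge\eta^{-2}(1-\Omega)$.

(5) By (\ref{shift}), $\|D(\omega,0)R_t\|\le2\sqrt n$. So $\|(1-\Pi)R_t\|\le2/\sqrt n\le\eta$. If $\Pi e_{\nu,A}\ne0$, then $\nu\le n^2$, and $\nu+\chi_A$ is supported in $\{g:\omega(g)\le n\}$. This set has at most $2N(2N)^{2\eta^{-1}\log n}\le n^{N-1}$ elements. Therefore ${\rm rank}\,\Pi\le(2n^2+2)^{n^{N-1}}\le\exp(n^N)$. \QED

\section{Two Technical Lemmas}

Let $\Delta^k$ be the standard simplex with the $\ell^1$ metric. Matrices carry the operator norm. For $k\ge1$, the group $K^0(\partial\Delta^k)/K^0(\Delta^k)$ is $\Z$ if $k$ is odd and $0$ if $k$ is even. The point of the next lemma is that the Lipschitz constant does not depend on $m$, and that the other bounds are linear in $m$.

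\begin{Lem}\label{Bott}
Let $k\ge1$ and $L\ge2$, and put $L'=L^{C^k}$. Let $p:\partial\Delta^k\to M_m$ be projection valued and $L$-Lipschitz on each face. Let $c$ be its class in $K^0(\partial\Delta^k)/K^0(\Delta^k)$. Then $|c|\le L'm$. If $c=0$, then for some $l\le L'm$ the function $p\oplus1_l\oplus0_l$ has an $L'$-Lipschitz projection valued extension to $\Delta^k$.
\end{Lem}

{\it Proof:} Let $I=[0,1]$. A {\it cycle} of size $m$ on $I^j$ is a function $a:I^j\to M_m$ together with a constant matrix $a_\infty$ such that $a=a_\infty$ on $\partial I^j$. We require either that $a$ and $a_\infty$ are projections, or that $a$ is unitary and $a_\infty=1$. A cycle has a class in $K_*(C_0(\mathbb R^j))$. A {\it $T$-contraction} is a homotopy of cycles from $a\oplus b$ to $a_\infty\oplus b$ which is constant on $\partial I^j$ and $T$-Lipschitz on $I^j\times I$. Here $b$ is a constant projection, or an identity matrix in the unitary case, of size at most $Tm$.

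We claim that the class of an $L$-Lipschitz cycle has absolute value at most $L^{C^{j+1}}m$, and that the cycle has an $L^{C^{j+1}}$-contraction if its class is zero. This is clear for $j=0$. For $j\ge1$ we construct a cycle on $I^{j-1}$ with the following properties, where $C_0$ is an absolute constant.

(i) It is $L^{C_0}$-Lipschitz, has size at most $L^{C_0}m$, and has the same class under the standard isomorphisms (\cite[Sections 8.2 and 9.2]{Bl}).

(ii) A $T$-contraction of it gives a $(TL)^{C_0}$-contraction of the original cycle.

\noindent The claim then follows by induction. Below, $y$ ranges over $I^{j-1}$.

{\it Projections.} Let $f(y,t)$ be the cycle. If $f',f''$ are projections with $\|f'-f''\|\le1/4$, the unitary part of $f''f'+(1-f'')(1-f')$ conjugates $f'$ to $f''$. Multiplying $O(L)$ such unitaries along the last coordinate gives an $O(L^2)$-Lipschitz unitary $w(y,t)$ with $wf_\infty w^*=f$. It equals $1$ if $t=0$ or $y\in\partial I^{j-1}$. The new cycle $u(y)$ is the restriction of $w(y,1)$ to the range of $f_\infty$.

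Write a contraction of it as a path $u_t$ of unitaries on the range of $h=f_\infty\oplus1$, with $u_0=1$ and $u_1=u\oplus1$. Then $v=(w\oplus1)u_t^*h$ satisfies $v^*v=h$ and $vv^*=f\oplus1$, and $v=h$ on $\partial I^j$. The range projections of
$$
\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}
\begin{pmatrix}v\cos\theta\\ h\sin\theta\end{pmatrix},\qquad 0\le\theta\le\pi/2,
$$
form the required contraction of $f$.

{\it Unitaries.} Write the cycle as $u(y,z)$ with $|z|=1$ and $u(y,1)=1$. We follow \cite{AB}, using a homotopy through invertible loops in three stages.

First move $u$ linearly to a Fej\'er mean $u'$ of order $l=O(L^2)$ with $\|u-u'\|\le1/2$. Next, $z^lu'\oplus1_{2lm}$ is carried to a linear loop $b_0+b_1z$ by multiplication on the left and right by two unipotent block matrices. The off-diagonal entries of one lie in the first row and have norm at most $2l+1$. The other is bidiagonal with subdiagonal entries $-z$. Scaling these entries joins both matrices to $1$, with norms and norms of inverses $l^{O(1)}$.

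For the third stage put $b=b_1(b_0+b_1)^{-1}$, so that $b_0+b_1z=(1-b+bz)(b_0+b_1)$. Let
$$
f=\frac1{2\pi i}\int_{|z|=1}b(1-b+bz)^{-1}dz.
$$
This is the Riesz idempotent of $b$ for the half plane ${\rm Re}>1/2$. Deform $1-b+bz$ through
$$
(1-f)(1-b+tbz)+f(t(1-b)+bz),\qquad 1\ge t\ge0 .
$$
The functions $(1-f)(1-b+\zeta b)^{-1}$ and $f(\zeta(1-b)+b)^{-1}$ extend holomorphically to $|\zeta|\le1$. By the maximum principle, the inverses along this deformation have norm $L^{O(1)}$.

Let $W_t(y,z)$ be the whole homotopy, starting at $z^lu\oplus1$, and normalize it to $W_t(y,z)W_t(y,1)^{-1}$. Divide on the right by the result of the same construction for $u=1$. We obtain a homotopy, equal to $1$ on $\partial I^j$, from $u\oplus1$ to
$$
(1-f+zf)(1-f_\infty+zf_\infty)^{-1},
$$
where $f_\infty$ is the idempotent obtained from $u=1$. Move $f$ and $f_\infty$ linearly to their range projections, and take unitary parts throughout. All norms and norms of inverses that occur are $L^{O(1)}$, and hence so are all Lipschitz constants. The resulting pair $(f,f_\infty)$ satisfies (i) and (ii). This proves the claim.

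If $k=1$, the function $p$ is a cycle on $I^0$. If $k\ge2$, identify $\Delta^k$ with a ball, deform $p$ to be constant on one hemisphere, and identify the other hemisphere with $I^{k-1}$. This multiplies Lipschitz constants by at most $C^k$. A contraction of the resulting cycle gives the extension. \QED

\begin{Lem}\label{Lin}
Let $A$ be an integer matrix with at most $r$ rows and at most $r$ columns, and with entries of absolute value at most $a\ge1$. Put $h=r(ra)^r$. Then the integer kernel of $A$ has a basis with entries bounded by $h$. If $Ax=c$ has an integer solution, then it has one with $\|x\|_\infty\le h(1+\|c\|_\infty)$.
\end{Lem}

{\it Proof:} All minors are bounded by $(ra)^r$. By Cramer's rule, the rational kernel has a basis $v_1,\dots,v_l$ of integer vectors with entries at most $(ra)^r$. The integer kernel contains the lattice spanned by these with finite index. So it has a basis of the form $\sum_{j\le i}t_{ij}v_j$ with $0\le t_{ij}\le1$. Cramer's rule also gives a rational solution $x'$ with $\|x'\|_\infty\le h\|c\|_\infty$. If $x'+\sum t_jv_j$ is an integer solution, replace each $t_j$ by its fractional part. \QED

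\section{An Extension Theorem}

\begin{NN}\label{Cx}
{\rm
We keep the notation of \ref{Not}. Let $X$ be the simplicial complex with vertex set $G$ whose simplices are the sets of at most $32N$ elements contained in some $gB$. Its points are finitely supported probability measures on $G$, and $G$ acts on it by left translation.

By a {\it cell} we mean a closed simplex of the barycentric subdivision. Thus a $k$-cell $\tau$ is a chain $\sigma_0\subset\dots\subset\sigma_k$ of simplices, and $k<32N$. We identify $\tau$ with $\Delta^k$ and write $\langle\tau\rangle=\sigma_k$. The stabilizer $H_\tau$ fixes $\tau$ pointwise. It acts freely on $\langle\tau\rangle$, so $|H_\tau|\le32N$. Let $X^k$ be the union of the cells of dimension at most $k$.

Every cell is a translate of one with $\langle\tau\rangle\subset B$, and there are at most $(2|B|+2)^{32N}$ of those. Put $r=\lceil\exp(N^3)\rceil$. Since $|B|\le(2N)^{3N}$, there are at most $r$ pairs $(\tau,\rho)$ with $\langle\tau\rangle\subset B$ and $\rho$ an irreducible representation of $H_\tau$.

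For finite $F\subset G$ put $\Gamma_F=BF\setminus\bigcap_{g\in B}gF$. Since $|gF\triangle F|\le2|g|\,|\partial F|$, we have
\begin{equation}\label{Gam}
|\Gamma_F|\le6N|B|\,|\partial F|\le r|\partial F|.
\end{equation}
Let ${\cal H}=\ell^2(G\times\Z)$, with $G$ acting by $\lambda$ in the first variable. Let $q$ be the projection onto $\ell^2(G\times\{1,2,\dots\})$, and put $p_F=q+\chi_{F\times\{0\}}$.
}
\end{NN}

\begin{Def}\label{Fam}
{\rm
Let $F\subset G$ be finite, possibly empty. An {\it $F$-family of type $(L,m)$} on $X^k$ is a map $x\mapsto p_x$ from $X^k$ to the projections on $\cal H$ such that

(1) $p_{gx}=\lambda_gp_x\lambda_g^*$ for all $g\in G$,

(2) $p$ is $L$-Lipschitz on each cell, and

(3) for each cell $\tau$ of $X^k$ there is an $H_\tau$-invariant set $Y_\tau\subset G\times\Z$ with $|Y_\tau|\le m$ such that $p_x-p_{gF}$ is supported on $Y_\tau$ for all $x\in\tau$ and $g\in\langle\tau\rangle$.
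}
\end{Def}

\begin{NN}\label{KT}
{\rm
Let $A_k$ be the $C^*$-algebra of continuous equivariant functions from $X^k$ to the compact operators ${\cal K}({\cal H})$, and let $A_{-1}=0$. The kernel $I_k$ of the restriction $A_k\to A_{k-1}$ is the direct sum of the algebras $C_0(\mathbb R^k)\otimes{\cal K}({\cal H})^{H_\tau}$, where $\tau$ runs over orbit representatives of $k$-cells. Each ${\cal K}({\cal H})^{H_\tau}$ is a direct sum of copies of the compact operators, one for each irreducible $\rho$. So $K_k(I_k)$ is free on the pairs $(\tau,\rho)$, and $K_{k+1}(I_k)=0$. We use the following part of the six-term exact sequence:
\begin{equation}\label{six}
K_0(I_k)\longrightarrow K_0(A_k)\longrightarrow K_0(A_{k-1})\stackrel{\ob}{\longrightarrow}K_1(I_k).
\end{equation}

If $p$ is an $F$-family on $X^k$, then $p-q\in A_k$. So the pair $(p,q)$ has a difference class in $K_0(A_k)$, which we denote by $[p]$.

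The direct sum of an $F$-family of type $(L,m)$ and an $\emptyset$-family of type $(L,m')$ is an $F$-family of type $(L,m+m')$, and the classes add. Here we identify $\Z\sqcup\Z$ with $\Z$ so that the positive indices correspond to each other and the first $0$ goes to $0$. If $p$ is an $\emptyset$-family, then conjugating $1-p$ by $j\mapsto1-j$ gives an $\emptyset$-family of the same type with class $-[p]$.
}
\end{NN}

\begin{Lem}\label{Ext}
Let $1\le k<32N$, and let $p$ be an $F$-family of type $(L,m)$ on $X^{k-1}$, where $L\ge2$ and $m\ge|\Gamma_F|$. Put $L'=L^{C^N}$. Then the coordinates of $\ob[p]$ are bounded by $L'm$. If $\ob[p]=0$, then $p$ extends to an $F$-family of type $(L',L'm)$ on $X^k$.
\end{Lem}

{\it Proof:} Let $\tau$ be a representative $k$-cell. Let $Y$ be the union of the sets $Y_{\tau'}$ for its $k+1$ facets $\tau'$ and of the set of points at which the $p_{gF}$, $g\in\langle\tau\rangle$, do not all agree. Then $Y$ is $H_\tau$-invariant and $|Y|\le(k+2)m$.

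On $\partial\tau$, the projection $p$ commutes with $\chi_Y$ and with $H_\tau$, and it is constant off $Y$. Its restriction to $\ell^2(Y)$ is therefore $\bigoplus_\rho1_\rho\otimes p^\rho$, where each $p^\rho$ has size at most $|Y|$. By naturality of (\ref{six}), the $(\tau,\rho)$ coordinate of $\ob[p]$ is, up to sign, the class of $p^\rho$ in $K^0(\partial\tau)/K^0(\tau)$. The first assertion now follows from Lemma \ref{Bott}.

Suppose that these classes vanish, and put $l=\lceil L^{C^k}|Y|\rceil$. Enlarge $Y$ by $l$ orbits of $H_\tau$ with positive second coordinate and $l$ with negative second coordinate. This adds at least $1_l\oplus0_l$ to each $p^\rho$. Lemma \ref{Bott} extends the enlarged $p^\rho$ over $\tau$. Keep $p$ constant off the enlarged set, which has at most $|Y|+64Nl$ elements. The extension commutes with $H_\tau$, so (1) of \ref{Fam} defines it consistently on the orbit of $\tau$. \QED

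An obstruction may well be nonzero. To cancel it we need controlled generators for the groups $K_0(A_k)$.

\begin{Lem}\label{Gen}
For each $k<32N$, the group $K_0(A_k)$ is generated by the classes of at most $r$ $\emptyset$-families of type $(T_0,T_0)$, where $T_0=\exp_2(N^C)$.
\end{Lem}

{\it Proof:} We construct generators of type $(L_k,m_k)$ by induction. Their number will not exceed the number of representative pairs $(\tau,\rho)$ with $\dim\tau\le k$.

For even $k$, the generator $(\tau,\rho)$ of $K_0(I_k)$ is represented by a family equal to $q$ outside the orbit of the interior of $\tau$. On $\tau$, we place in the $\rho$-component a rank one projection if $k=0$, and the Clifford Bott projection of size $2^{k/2}$ on $\tau/\partial\tau$ if $k>0$. These families have type $(C^N,C^N)$. This settles $k=0$, with $L_0=m_0=C^N$.

Let $p^1,\dots,p^l$ be the generators on $X^{k-1}$, and put $L_k=L_{k-1}^{C^N}$. By Lemma \ref{Ext}, the matrix with columns $\ob[p^i]$ has entries bounded by $L_km_{k-1}$. Choose a basis of its integer kernel by Lemma \ref{Lin}. For each basis vector $x$, the class $\sum x_i[p^i]$ is represented by a direct sum as in \ref{KT}. Lemma \ref{Ext} extends this sum to a family of type $(L_k,m_k)$ on $X^k$, where
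$$
m_k=(rL_km_{k-1})^{r+2}.
$$
By (\ref{six}), these families and the generators of $K_0(I_k)$ generate $K_0(A_k)$. There are fewer than $32N$ steps, so $\log L_k\le\exp(CN^2)$ and $\log m_k\le\exp(CN^4)$. \QED

\begin{thm}\label{Exist}
Let $T=\exp_2(N^C)$, and let $F\subset G$ be finite and nonempty. There are a map $x\mapsto p_x$ from $X$ to the projections on $\cal H$, and a set $Y_0\subset G\times\Z$ containing $\Gamma_F\times\{0\}$, such that

(1) $p_{gx}=\lambda_gp_x\lambda_g^*$ for all $g\in G$,

(2) $\|p_x-p_{x'}\|\le T\|x-x'\|_1$ if $x$ and $x'$ lie in one simplex of $X$,

(3) $p_x-p_F$ is supported on $Y_0$ whenever the support of $x$ lies in $B$, and

(4) $|Y_0|\le T|\partial F|$.
\end{thm}

{\it Proof:} At the barycenter of a simplex $\sigma$ take the projection $p_{\sigma F}$. By (\ref{Gam}), this is an $F$-family of type $(T_0,r|\partial F|)$ on $X^0$.

Suppose that $p$ is an $F$-family of type $(L,m)$ on $X^{k-1}$, with $L\ge T_0$ and $m\ge r|\partial F|$. Let $p^i$ be the generators given by Lemma \ref{Gen}. Since $[p]$ is an integer combination of the $[p^i]$, the system
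$$
\sum_ix_i\,\ob[p^i]=-\ob[p]
$$
has an integer solution. The class $[p]$ itself may be as large as $|F|$. But by Lemma \ref{Ext} the right side is bounded by $L'm$, where $L'=L^{C^N}$, and the coefficients are bounded by $\exp_2(N^C)$. So Lemma \ref{Lin} gives a solution with $\|x\|_\infty\le\exp_2(N^C)L'm$.

Add to $p$ the direct sum which represents $\sum x_i[p^i]$. The new $F$-family has zero obstruction. By Lemma \ref{Ext} it extends to $X^k$, with type $(L',\exp_2(N^C)L'^2m)$.

After fewer than $32N$ steps we have an $F$-family on $X$ of type $(T_1,T_1|\partial F|)$, where $T_1=\exp_2(N^C)$. Passing from the metrics of the cells to that of a simplex of $X$ multiplies the Lipschitz constant by at most $64N$. Let $Y_0$ be the union of $\Gamma_F\times\{0\}$ and the at most $r$ sets $Y_\tau$ with $\langle\tau\rangle\subset B$. \QED

\section{The Main Theorem}

\begin{thm}\label{Main}
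There is an absolute constant $C$ with the following property. Let $G$ be an infinite group generated by a finite symmetric set $S$ containing $e$, and let $0<\ep<1$. Suppose that $N=\Fol(10^{12}\ep^{-4})$ is finite, and put $M=\exp_3(N^C)$. Then for every finite $F\subset G$ there are a projection $P$ on $\ell^2(G)$ and a set $Y\subset G$ such that

(1) $\|\lambda_sP-P\lambda_s\|<\ep$ for all $s\in S$,

(2) $P-\chi_F$ is supported on $Y$, and

(3) $|Y|\le M|\partial F|$.
\end{thm}

{\it Proof:} We may assume that $F\neq\emptyset$. Take $\eta=\ep/1000$ in \ref{Not}. Let $p$, $T$ and $Y_0$ be given by Theorem \ref{Exist}. In \ref{Fock} take
$$
n=\lceil100|\Sigma|N^2T\rceil\le\exp_2(N^C).
$$
Let $\pi=\lambda\otimes U$ act on ${\cal L}={\cal H}\otimes{\cal F}$. Operators on either factor are also regarded as operators on $\cal L$.

\medskip
Step (I): (Evaluate the family on the occupation numbers.)

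Given $\nu$, define $w_\nu(g)=(\nu(g)/n-1/(8N))_+$ for $g\in\Sigma$, and $w_\nu(g)=0$ otherwise. Put
$$
\theta(\nu)=\min\{1,\,8N\|w_\nu\|_1\}\cdot\min\Big\{1,\,\Big(3-\sum_{g\in\Sigma}\nu(g)/n\Big)_+\Big\}.
$$
If $\theta(\nu)\ne0$, then $x(\nu)=w_\nu/\|w_\nu\|_1$ is supported on at most $24N$ points of $B$, so it belongs to $X$. Define
$$
\Phi(\nu)=\theta(\nu)(p_{x(\nu)}-p_F),\qquad \bp(\nu)=p_F+\Phi(\nu),
$$
with $\Phi(\nu)=0$ if $\theta(\nu)=0$. Let $\Phi$ and $\bp$ act on ${\cal H}\otimes e_{\nu,A}$ by these operators. Then $0\le\bp\le1$, and $\bp$ commutes with $\gamma$ and $\Pi$.

Suppose that $V(\nu)\le1/4$. Then $\nu(g)/n<1/(16N)$ for $g\notin\Sigma$, and $\sum_g\nu(g)/n\le25/16$. Also $\nu(g)/n\ge9/(16N)$ for some $g\in F_0$. Hence $\theta(\nu)=1$, and $w_\nu=(\nu/n-1/(8N))_+$ on all of $G$. In particular $\bp(\nu)=p_{x(\nu)}$ is a projection. If $V(\nu)\le1/10$ and $s\in S$, then
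$$
V(s^{-1}\nu)\le(1+\eta)(V(\nu)+2\eta^2)\le1/4,
$$
and so $x(s^{-1}\nu)=s^{-1}x(\nu)$. Therefore
\begin{equation}\label{good}
\bp^2=\bp\ \mbox{ where }V\le1/4,\qquad \pi_s\bp\pi_s^*=\bp\ \mbox{ where }V\le1/10 .
\end{equation}

The operator $\Phi$ commutes with every $\psi_g$, and with $a_g$ for $g\notin\Sigma$. Let $g\in\Sigma$ and $\nu'=\nu+\delta_g$. Then $|\theta(\nu')-\theta(\nu)|\le(8N+1)/n$. If both values are nonzero, then $x(\nu)$ and $x(\nu')$ lie in one simplex, at distance at most $2/(n\|w_\nu\|_1)$. Since $\theta(\nu)\le8N\|w_\nu\|_1$, in all cases
$$
\|\Phi(\nu')-\Phi(\nu)\|\le25NT/n .
$$
This difference vanishes unless $\nu'(g)\le3n$. So $\|[\Phi,a_g]\|\le25NT\sqrt{3n}/n$. As $\omega\le\sqrt N$ on $\Sigma$, we get
$$
\|[\Phi,D_0]\|\le100|\Sigma|N^{3/2}T/(\eta n)\le\eta
$$
on the algebraic tensor product of $\cal H$ and ${\cal F}_0$. This is a core and is preserved by $\Phi$. Hence
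\begin{equation}\label{comm}
\|[\Phi,R_0]\|\le\eta.
\end{equation}

\medskip
Step (II): (Construct an almost invariant approximate projection on $\cal L$.)

Put $Y_1=SY_0$. In the factor $\cal H$, the operators $\Phi$, $\bp^2-\bp$ and $\pi_s\bp\pi_s^*-\bp$ $(s\in S)$ are supported on $Y_1$. For $y\in G\times\Z$ let $t(y)=\eta^2d(y,Y_1)$, where distinct copies of $G$ are at infinite distance. Define
$$
\bR=\bigoplus_{y\in G\times\Z}R_{t(y)},\qquad E=o+\bp\bR .
$$
By \ref{LR}(2), $\|\pi_s\bR\pi_s^*-\bR\|\le5\eta$. The operator $\bR$ commutes with $p_F$ and equals $R_0$ over $Y_1$. So (\ref{comm}), (\ref{good}) and \ref{LR}(3) give
$$
\|[\bp,\bR]\|\le\eta,\qquad\|(\bp^2-\bp)\bR\|\le\eta,\qquad\|(\pi_s\bp\pi_s^*-\bp)\bR\|\le10\eta .
$$
By \ref{LR}(1), $E^2-E=(\bp^2-\bp)\bR^2+\bp[\bR,\bp]\bR$. Consequently
$$
\|E-E^*\|\le\eta,\qquad\|E^2-E\|\le2\eta,\qquad\|\pi_sE\pi_s^*-E\|\le15\eta\quad(s\in S).
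$$

\medskip
Step (III): (Cut down to a finite rank perturbation.)

Let $E_\infty=o+p_F\otimes\Omega$, which is a projection. Put $Y_2=\{y:t(y)\le\log n\}$ and $Q=\chi_{Y_2}\otimes\Pi$. Then $Q$ commutes with $E_\infty$, and
$$
|Y_2|\le|S|^{\eta^{-2}\log n}|Y_1|\le n^N|Y_1|.
$$
The difference $E-E_\infty$ commutes with $\chi_{Y_2}$. Off $Y_2$ it has norm at most $\eta$, by \ref{LR}(4). Over $Y_2$ it is within $2\eta$ of its compression by $\Pi$, by \ref{LR}(5). Put
$$
Z=Q\Big(\frac{E+E^*}2-E_\infty\Big)Q,\qquad E'=E_\infty+Z.
$$
Then $\|Z\|\le2$, $E'$ is self-adjoint and $\|E'-E\|\le3\eta$. Therefore
\begin{equation}\label{Ep}
\|E'^2-E'\|\le20\eta,\qquad\|\pi_sE'\pi_s^*-E'\|\le21\eta\quad(s\in S).
\end{equation}

\medskip
Step (IV): (Absorb the auxiliary dimensions into $\ell^2(G)$.)

Write ${\cal L}={\cal L}_0\oplus{\cal L}_+\oplus{\cal L}_-$. Here ${\cal L}_0=\ell^2(G\times\{0\})\otimes e_{0,\emptyset}$ is identified with $\ell^2(G)$, and ${\cal L}_+$ is the range of $o+q\otimes\Omega$. The three summands are $\pi$-invariant, and $E_\infty=\chi_F\oplus1\oplus0$.

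Let $W=Q{\cal L}$ and $W'=\sum_{s\in S}\pi_sW$. Both spaces split along this decomposition, say $W'=W_0'\oplus W_+'\oplus W_-'$. Put $m=\dim W'$. Then $W'_0=\ell^2(Y_3)$ for a set $Y_3\supset\Gamma_F$ with $|Y_3|\le m$. The bounds above give
$$
m\le4N^2n^N\exp(n^N)\,T\,|\partial F|.
$$
Hence $10N^3m\le M|\partial F|$ for a suitable absolute $C$. If $|F|\le10N^3m$, take $P=0$ and $Y=F$. So assume that $|F|>10N^3m$.

Choose orthonormal bases $(v_j^\pm)$ of the spaces $\sum_{g\in F_0}\pi_g^{-1}W'_\pm$. Each has at most $Nm$ elements. We choose $y_j^\pm\in G$ such that the sets $SF_0y_j^\pm$ are pairwise disjoint and
$$
SF_0y_j^+\subset F\setminus Y_3,\qquad SF_0y_j^-\subset G\setminus(F\cup Y_3).
$$
The $y_j^-$ exist because $G$ is infinite. The $y_j^+$ can be chosen one at a time. Indeed, at least $|F|-|\Gamma_F|\ge|F|-m$ elements $y$ satisfy $SF_0y\subset F$. The set $Y_3$ excludes at most $2Nm$ of them, and each earlier choice excludes at most $4N^2$.

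We now use Fell's absorption principle, localized by $\xi$. Define an isometry $J:W'\to\ell^2(G)$ to be the identity on $W_0'$ and
$$
Jv=\sum_{g\in F_0}\sum_j\xi(g)\langle\pi_g^{-1}v,v_j^\pm\rangle\,\delta_{gy_j^\pm}\qquad(v\in W'_\pm).
$$
Then $\chi_FJ=JE_\infty$ on $W'$. For $s\in S$ we have $\lambda_sJ=J\pi_s$ on $W\cap{\cal L}_0$. For $v\in W\cap{\cal L}_\pm$,
$$
\lambda_sJv-J\pi_sv=\sum_{g\in SF_0}\sum_j(s\xi-\xi)(g)\langle\pi_g^{-1}\pi_sv,v_j^\pm\rangle\,\delta_{gy_j^\pm}.
$$
By (\ref{xi}), $\lambda_sJ-J\pi_s$ has norm at most $2\eta^2$ on $W$.

Put $P'=\chi_F+JZJ^*$. The operators $E'^2-E'$ and $\pi_sE'\pi_s^*-E'$ vanish on the orthogonal complement of $W'$. From $\chi_FJ=JE_\infty$ we get
$$
P'^2-P'=J(E'^2-E')J^*.
$$
Also $\pi_sE_\infty\pi_s^*-E_\infty=\chi_{sF}-\chi_F$ is supported on $Y_3$, where $J$ is the identity. Hence
$$
\|(\lambda_sP'\lambda_s^*-P')-J(\pi_sE'\pi_s^*-E')J^*\|\le4\eta^2\|Z\|\le\eta .
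$$
By (\ref{Ep}), $\|P'^2-P'\|\le20\eta$ and $\|[\lambda_s,P']\|\le22\eta$.

Let $P$ be the spectral projection of $P'$ for $(1/2,\infty)$. Then $\|P-P'\|\le40\eta$, so $\|[\lambda_s,P]\|\le102\eta<\ep$. Let $Y$ be the union of $Y_3$ and the sets $SF_0y_j^\pm$. Then $P'-\chi_F$ is supported on $Y$, and so is $P-\chi_F$. Finally, $|Y|\le m+4N^2m\le M|\partial F|$. \QED

\begin{Remark}
{\rm
The factor $|\partial F|$ cannot be improved. Suppose that (1) and (2) hold, and let $y\in F$ and $sy\in\partial F$. If neither $y$ nor $sy$ lay in $Y$, we would have $(\lambda_sP-P\lambda_s)\delta_y=\delta_{sy}$, contrary to (1). So $\partial F\subset SY$, and $|Y|\ge|\partial F|/|S|$.
}
\end{Remark}

\begin{Cor}\label{Cor}
Let $G$, $S$ and $M$ be as in Theorem \ref{Main}, with $G$ amenable and $0<\ep\le1/2$. Then there is a projection $P$ on $\ell^2(G)$ with $P\delta_e=\delta_e$, $\|[\lambda_s,P]\|<\ep$ for $s\in S$, and
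$$
k={\rm rank}\,P\le2\,\Fol(M/\ep).
$$
The map $\phi:G\to M_k$ given by $\phi(g)=P\lambda_gP$ satisfies
$$
\|\phi(gh)-\phi(g)\phi(h)\|\le|g|\,|h|\,\ep^2\quad(g,h\in G),\qquad|{\rm tr}\,\phi(g)|\le2\ep\quad(g\ne e),
$$
where ${\rm tr}$ is the normalized trace.
\end{Cor}

{\it Proof:} Apply the theorem to a set $F$ with $|F|=\Fol(M/\ep)$ and $|\partial F|\le\ep|F|/M$. Then $|Y|\le\ep|F|$, so $|F|/2\le k\le2|F|$. After a right translation, $e\in F\setminus Y$, and so $P\delta_e=\delta_e$. The first estimate follows from $\phi(gh)-\phi(g)\phi(h)=P\lambda_g(1-P)\lambda_hP$. For $g\ne e$ we have ${\rm Tr}(P\lambda_g)={\rm Tr}(\chi_YP\chi_Y\lambda_g)$, which has absolute value at most $|Y|$. \QED

Since $\|P\delta_g-\delta_g\|\le|g|\ep$, these projections tend strongly to $1$ as $\ep\to0$. Thus they quasidiagonalize the regular representation.

\end{document}
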